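# The arithmetic inner product formula with arbitrary ramification

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the arithmetic inner product formula for $\mathrm U(r,r)$ over any CM extension $E/F$ with $F\ne\mathbb Q$, for representations of minimal weight that are generic at the non-split finite places. There is no restriction on the ramification of $E/F$ or of the representation. As a consequence, for every conjugate self-dual cuspidal representation of $\mathrm{GL}_{2r}(\mathbb A_E)$ of minimal weight, a simple central zero gives a nonzero class in the expected Chow group.

## 1. Introduction

Let $E/F$ be a CM extension with $F\neq\mathbb Q$. Let $n=2r$, and let $G=\mathrm U(r,r)$ be the quasi-split unitary group. Let $\pi$ be a cuspidal representation of $G(\mathbb A_F)$ satisfying:

$(*)$ At each infinite place, $\pi_v$ is the holomorphic discrete series of Harish-Chandra parameter $\{\frac{n-1}2,\dots,\frac{1-n}2\}$. At each finite place, $\pi_v$ is tempered. The root number is $\varepsilon(\pi)=-1$.

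Theta dichotomy attaches to $\pi$ a totally positive definite incoherent hermitian space $V$ of rank $n$. Put $H=\mathrm U(V)$, and let $\sigma$ be the theta lift of $\pi^\infty$ to $H(\mathbb A_F^\infty)$. Let $X_L/E$ be the associated projective Shimura varieties, of dimension $n-1$.

Integrating a holomorphic form $\varphi\in\pi$ against Kudla's generating series gives a class $\Theta_\phi(\varphi)\in \mathrm{CH}^r(X_L)^0_{\mathbb C}$. Liu [Liu] conjectured the *arithmetic inner product formula*
$$\langle\Theta_{\phi_1}(\varphi_1),\Theta_{\phi_2}(\varphi_2)\rangle^\natural=\frac{L'(\frac12,\pi)}{b_{2r}(0)}\,C_r^{[F:\mathbb Q]}\prod_{v\nmid\infty}\mathfrak Z^\natural_v(\bar\varphi_{1v},\varphi_{2v},\phi_{1v}\otimes\bar\phi_{2v}).\tag{1}$$
The normalizations are those of [LL1, Theorem 1.7]. The left side is Beilinson's height, $\mathfrak Z_v^\natural$ is the normalized doubling zeta integral, and $C_r\neq0$ is its archimedean value.

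### Previous results

Liu [Liu] proved (1) for $r=1$. For $r\ge2$, the best results known to me are the following.

- Li and Liu [LL1] assume that $E/F$ is unramified at all finite places. They take $\pi_v$ to be a principal series at split places, and unramified or almost unramified at inert places.
- In [LL2] they allow any $\pi_v$ at split places and spherical $\pi_v$ at ramified places, subject to conditions on absolute ramification.
- Chi [Chi] also allows certain almost spherical $\pi_v$ at ramified places.
- Raum [Rau] proved the modularity of the generating series, which was Hypothesis 4.5 of [LL1]. So $\Theta_\phi(\varphi)$ is always defined.

In all these results for $r\geq2$, every 2-adic place splits in $E$, and $\pi_v$ has Iwahori-fixed vectors at every non-split place.

### New results

**Theorem A.** *Let $\pi$ satisfy $(*)$. Suppose that at each finite place not split in $E$, the representation $\pi_v$ is generic for some Whittaker datum. Then (1) holds for all test vectors. In particular, if $L'(\frac12,\pi)\ne0$, then*
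$$\mathrm{Hom}_{H(\mathbb A_F^\infty)}\Big(\sigma,\ \varinjlim_L \mathrm{CH}^r(X_L)^0_{\mathbb C}\Big)\ne0.\tag2$$

Thus $E/F$ may be wildly ramified, and $\pi_v$ may be supercuspidal of any depth at non-split places. The Galois hypothesis [LL1, Hypothesis 6.6] is not assumed.

Theorem A contains the cases treated in [LL1, LL2]. At a non-split place, their $L$-parameters are sums of unramified characters and at most one two-dimensional Steinberg block. Such a packet has at most two members on $G(F_v)$, and each is generic for one of the Whittaker data (see [GGP, §10]).

**Corollary B.** *Let $\Pi$ be any conjugate self-dual cuspidal representation of $\mathrm{GL}_{2r}(\mathbb A_E)$ with the infinitesimal character of the trivial representation. If $\mathrm{ord}_{s=1/2}L(s,\Pi)=1$, then (2) holds for some $\pi$ with base change $\Pi$.*

*Proof.* The archimedean components force $\Pi$ to be conjugate-symplectic, and $\Pi$ is tempered by [Car]. Since $\Pi$ is cuspidal, every member of its global packet on $G$ is cuspidal automorphic [Mok]. Choose a member that is holomorphic at infinity and generic at all finite places, and apply Theorem A. ∎

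For example, this applies to $\mathrm{Sym}^{2r-1}A_E$ for every modular non-CM elliptic curve $A/F$, by [NT]. In [LL2], $A$ must have good reduction at all non-split places.

The theorem does not cover $F=\mathbb Q$, higher weights, or non-generic components at non-split places. Like [LL1], it uses the endoscopic classification [Mok, KMSW].

### Method

Earlier proofs compute each non-split local height by a Kudla–Rapoport formula on a regular model. We instead choose test functions for which all bad local heights vanish.

Averaging against a Whittaker character gives test functions whose horospherical integrals vanish (§3). The resulting cycles specialize to zero away from the basic locus (§5). On the basic locus, the height is governed by theta lifts from a definite unitary group, and these vanish because $L(\frac12,\pi)=0$ (§6).

Regular test functions, multiplicity one, and the principle that bad places contribute coherent theta series come from [YZZ, Liu, LL1]. Other borrowed ideas are credited where they occur.

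## 2. Input from Li–Liu

Unexplained notation is that of [LL1]. Fix a finite set $\Sigma$ of primes containing $2$ and the primes ramified in $E$. Let $R$ be the set of places of $F$ above $\Sigma$, and let $R'\subset R$ be the non-split ones. We take $\Sigma$ so large that $\pi$, $V$ and the given test vectors are unramified outside $R$, and that $R'$ contains places of two residue characteristics. Fix a prime $\ell\notin\Sigma$.

Levels $L=\prod L_v$ are hyperspecial outside $R$ and sufficiently small at each place of $R$. Let $\mathbb S$ be the spherical Hecke algebra over $\mathbb Z$ at the split places outside $R$, and let $\chi$ be its character attached to $\pi$. Then $s^*Z_T(\phi)=Z_T(s\phi)$ and $s^*\Theta_\phi(\varphi)=\overline{\chi(s)}\,\Theta_\phi(\varphi)$.

A function on $V_v^{2r}$ is *regular* if it is supported on bases of $V_v$. An element of $\mathbb S\otimes\overline{\mathbb Q}$ is *trivializing* if it kills $H^{2r}(X_L\otimes E_u,\mathbb Q_\ell(r))$ for all finite $u\nmid\ell$.

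We use four results of [LL1]. None restricts the ramification inside $R$.

**(L1)** (Remark 3.5; Proposition 3.6 and its proof.) Let $v$ be finite. The local zeta integral converges absolutely at $s=0$ and is a nonzero multiple of $\mathfrak Z_v^\natural$. It spans the space of $G(F_v)^2\times H(F_v)$-invariant forms on $\pi_v^\vee\otimes\pi_v\otimes\mathscr S(V_v^{2r})$. It vanishes on Siegel–Weil sections from the other hermitian space of rank $n$. The big theta lift of $\pi_v$ is irreducible.

**(L2)** (Propositions 3.7 and 3.10.) Let $\Phi$ be Gaussian at infinity, with finite part $\phi_1\otimes\bar\phi_2$. The integral of $E'(0,(g_1,g_2),\Phi)$ against $\bar\varphi_1(g_1)\varphi_2(g_2)$ is the right side of (1). If $\Phi$ is regular at $R'$ and $g$ is trivial at $R'$, then $E'(0,g,\Phi)=\sum_{w\text{ non-split}}\mathfrak E_w(g)$, where
$$\mathfrak E_w(g)=\sum_{\mathrm{Diff}(T,V)=\{w\}}W'_T(0,g_w,\Phi_w)\prod_{v\ne w}W_T(0,g_v,\Phi_v).$$
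Here $T$ runs over nonsingular hermitian matrices.

**(L3)** (Lemma 7.2 and Propositions 8.1 and 10.1, as combined in the proof of Lemma 11.1.) Let $\phi_1,\phi_2$ be standard outside $R$, with $\phi_1\otimes\bar\phi_2$ regular at $R'$. Let each of $s_1,s_2$ be a product of two trivializing elements, and let $\Phi$ have finite part $s_1\phi_1\otimes\overline{s_2\phi_2}$. For $T_i>0$ and $g_i\in G(\mathbb A_F^R)$, the cycles
$$c_i=\omega(g_{i\infty})\phi^0_\infty(T_i)\cdot Z_{T_i}(s_i\,\omega(g_i^\infty)\phi_i)\tag3$$
are disjoint. Let $\mathfrak h_{T_1,T_2}(g_1,g_2)$ be the part of their height coming from places not above $R$. Let $\mathfrak F\subset G(\mathbb A_F^R)$ be a fundamental domain modulo $G(F)$ and a small level. Then
$$\mathrm{vol}^\natural(L)\int_{\mathfrak F}\bar\varphi_1(g_1)\sum_{T_1>0}\mathfrak h_{T_1,T_2}(g_1,g_2)\,dg_1=\int_{\mathfrak F}\bar\varphi_1(g_1)\sum_{w\notin R}\mathfrak E_w(g_1,g_2)_{T_2}\,dg_1.\tag4$$
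The subscript $T_2$ selects all terms with lower diagonal block $T_2$. At infinite places this includes terms with indefinite upper block. They come from empty cycles and complete the Kudla–Millson series in the proof of Proposition 10.1.

**(L4)** (Proof of Lemma B.4.) Let $K$ be a finite extension of $E_u$, with $u\nmid\ell$ finite. For a combination $c$ of smooth projective $(r-1)$-folds mapping to $X_{L,K}$, let $\int_c$ denote pullback of a class in $H^{2r-1}(-,\mathbb Q_\ell(r))$ followed by the trace to $H^1(K,\mathbb Q_\ell(1))=\mathbb Q_\ell$. Up to a nonzero factor, the local index of $c_1,c_2$ is $\int_{c_1}\gamma_2$. Here $\gamma_2$ is any class on the complement of $c_2$ whose boundary is the class of $\bar c_2$.

Chi [Chi] notes that Hypothesis 6.6 can be avoided by work of Kisin–Shin–Zhu. We need only the following consequence of it, which we prove directly in the spirit of [Nek].

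**Lemma 2.1.** *There is a trivializing $s$ with $\chi(s)=1$.*

*Proof.* Let $M$ be the $\chi$-part of $H^{n-1}(X_{L,\bar E},\overline{\mathbb Q}_\ell)$. The proof of [LL1, Proposition 6.9] reduces the claim to $H^1(E_u,M(r))=0$ for all finite $u\nmid\ell$. By local duality and the Euler characteristic formula, it suffices to prove the following. Over some finite extension $E'$, every irreducible constituent $\rho'$ of $M$ has Weil–Deligne representations that are pure of weight $n-1$ at all finite places prime to $\ell$.

Let $\rho$ be the sum of the Galois representation of $\pi$ and its conjugate. It has this purity property by [Car]. Take $E'$ Galois over $\mathbb Q$ and large enough that $X_{L,E'}$ is a union of components of the PEL variety of [LL1, §5].

Apply the Eichler–Shimura relation [Wed, DvHKZ] at primes split in $E'$. With Chebotarev's theorem, it shows that the characteristic polynomial of $\rho(g)$ kills $\rho'(g)$ for all $g\in\mathrm{Gal}(\bar E/E')$. This identity extends to the reductive Zariski closure $\mathbf G$ of the image of $\rho\oplus\rho'$. So the kernel of $\rho$ on $\mathbf G$ is normal and unipotent, hence trivial.

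Therefore $\rho'$ is a summand of some $\rho^{\otimes a}\otimes(\rho^\vee)^{\otimes b}$. It is thus pure of a single weight at all finite places prime to $\ell$. A place of good reduction shows that this weight is $n-1$. ∎

## 3. Null test functions

Let $v$ be a finite place of $F$, and let $w$ be a place of $E$ above it. An *isotropic subspace of type $w$* is a nonzero subspace $I$ of the factor $V_w$ of $V_v$ with $I\subset I^\perp$. If $v$ splits, the last condition is automatic.

Call $\phi\in\mathscr S(V_v^r)$ *$w$-null* if, for every such $I$,
$$\int_{I^r}\phi(y+z)\,dz=0\qquad\text{for all }y\in(I^\perp)^r.\tag5$$
By Fubini's theorem, it suffices to check this for lines.

**Proposition 3.1.** *For each $v\in R$ there are $\phi_1,\phi_2\in\mathscr S(V_v^r)$ with $\mathfrak Z_v^\natural(\cdot,\cdot,\phi_1\otimes\bar\phi_2)\ne0$ such that:*

1. *if $v=w\bar w$ splits, then $\phi_1$ is $w$-null and $\phi_2$ is $\bar w$-null;*
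2. *if $v$ does not split, then $\phi_1$ is null and $\phi_1\otimes\bar\phi_2$ is regular.*

We drop $v$ from the notation. For a section $f$ of the degenerate principal series at $s=0$, put
$$m_f(g)=f(\mathbf w_r(g^{-1},1)),\qquad z_f=\int_Gm_f(g)\pi(g)\,dg.$$
The zeta integral is $\langle\varphi^\vee,z_f\varphi\rangle$. For the section attached to $\phi_1\otimes\bar\phi_2$, the function $m_f(g)$ is a constant times $\langle\phi_1,\omega(g)\phi_2\rangle$. In particular $\phi_1\mapsto z_f\varphi$ is $G$-equivariant.

*Proof of (1).* Fourier transform in the $V_w$-variables identifies $\mathscr S(V^r)$ with $\mathscr S(V_{\bar w}^n)=\mathscr S(\mathrm{Mat}_n(F))$, on which $G\times H$ acts linearly. Condition (5) becomes vanishing on $n$-tuples that lie in a hyperplane. So the subrepresentation $C_c^\infty(\mathrm{GL}_n(F))$ consists of $w$-null functions.

Its matrix coefficients include the characteristic functions of small compact open subgroups of $G$. Hence it maps nontrivially, and so surjectively, to the irreducible maximal $\pi$-isotypic quotient of $\mathscr S(V^r)$. The same holds for $\bar w$. The zeta integral factors through this quotient in each variable, which proves (1). ∎

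Now let $E$ be a field. Let $U_r\subset\mathrm{GL}_r(E)$ be the upper unipotent group and $U=\{n(b)m(u):u\in U_r\}$. By genericity, $\pi$ has a nonzero Whittaker functional $\lambda$ for a character
$$\theta(n(b)m(u))=\psi(\operatorname{tr}T_0b)\,\psi_E\Big(\sum_i u_{i,i+1}\Big),\qquad T_0=\mathrm{diag}(0,\dots,0,\tau),\quad\tau\neq0.$$

We use the following observation twice.

**(†)** Let $U_r$ act on a locally closed set of tuples $(x_1,\dots,x_r)$ in which $x_1,\dots,x_{r-1}$ are always linearly dependent. Then the set carries no nonzero $\theta^{\pm1}$-equivariant distribution.

Indeed, $x_i=\sum_{j<i}a_jx_j$ for some $i<r$. Adding multiples of this relation to $x_{i+1}$ gives a subgroup of the stabilizer on which $\theta$ is nontrivial. Now apply [BZ, §6].

**Lemma 3.2.** *For $0\ne\varphi\in\pi$, there is a regular $\Phi$ with $\lambda(z_{f_\Phi}\varphi)\ne0$.*

*Proof.* This extends [LL1, Proposition 3.13] to the non-smooth functional $\lambda$.

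For $\xi\in\mathscr S(\mathrm{Herm}_{2r})$, let $f_\xi$ be the section supported on the big cell and given there by $\hat\xi$. If $\Phi$ is regular, then $f_\Phi$ is a multiple of $f_\xi$, where $\xi$ is the pushforward of $\Phi$ under the moment map. Every $\xi$ supported on $\det T\ne0$ is a sum of such pushforwards from the two hermitian spaces. By (L1), it therefore suffices to find $\xi$ supported on $\det T\neq0$ with $\mathcal D(\xi):=\lambda(z_{f_\xi}\varphi)\ne0$.

*Step 1: convergence.* Put $W(g)=\lambda(\pi(g)\varphi)$, and let $f^0$ be a positive section. At a Cartan representative $m(\mathrm{diag}(t_i))$ with all $|t_i|\ge1$, we have $m_{f^0}\asymp\prod|t_i|_E^{-r}$. So $m_{f^0}(g)\ll\Xi(g)\|g\|^{-2\epsilon}$ for some $\epsilon>0$, where $\Xi$ is Harish-Chandra's function.

In Iwasawa coordinates $g=utk$, with modulus character $\delta$, temperedness and [Wal, II.4.5] give
$$|W(tk)|\ll\delta^{1/2}(t)(1+\log\|t\|)^d,\qquad\int_Um_{f^0}(utk)\,du\ll\delta^{1/2}(t)\|t\|^{-\epsilon}.\tag6$$
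Hence the following integrals converge absolutely:
$$\mathcal D(\xi)=\int_Gm_{f_\xi}W=\int_{U\backslash G}F_\xi W,\qquad F_\xi(g)=\int_Um_{f_\xi}(ug)\theta(u)\,du.$$

*Step 2: an $L^2$ bound.* Write $T=(T_1,X,T_2)$, with $X$ the off-diagonal block. For $g=n(b_1)m(a)\mathtt w_rn(b_2)$, the matrix identity in the proof of [LL1, Proposition 3.13] gives, up to a constant,
$$m_{f_\xi}(g)=|\det a|_E^r\int\xi(T)\,\psi(-\operatorname{tr}(b_1T_1+b_2T_2))\,\psi_E(-\operatorname{tr}Xa)\,dT.$$
In these coordinates $dg=|\det a|_E^{-2r}db_1\,da\,db_2$, with additive measures.

Every compactly supported smooth function on this cell is some $m_{f_\xi}$, so $\mathcal D\ne0$. Integration in $b_1$ shows that $\mathcal D(\xi)$ depends only on $\xi_0=\xi(T_0,\cdot,\cdot)$. As a distribution in $\xi_0$, it is $\theta^{\pm1}$-equivariant under $X\mapsto Xu$.

By (†), we can choose $\xi$ with $\mathcal D(\xi)\ne0$ such that the first $r-1$ columns of $X$ are independent on $\operatorname{supp}\xi_0$. The group $U_r$ acts properly on such matrices.

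Let $\xi'$ be any Schwartz function with $\operatorname{supp}\xi'\subset\operatorname{supp}\xi$. Unfolding, which is justified by (6), and Plancherel's formula in $(a,b_2)$ give
$$\|F_{\xi'}\|^2_{L^2(U\backslash G)}\ll\int_{U_r}\int|\xi_0'(Xu,T_2)\,\xi_0'(X,T_2)|\,dX\,dT_2\,du\ll\|\xi_0'\|_2^2.\tag7$$
The last step holds because $u$ ranges over a fixed compact set.

*Step 3: truncation.* Let $\xi_N$ be the restriction of $\xi$ to $|\det T|\le q^{-N}$. The polynomial $\det T$ is nonzero on the slice $T_1=T_0$. So (7) gives $\|F_{\xi_N}\|_2\ll q^{-cN}$ for some $c>0$.

Also $\hat\xi_N$ is uniformly bounded and supported in a ball of radius $O(q^N)$. Hence $|f_{\xi_N}|\ll q^{CN}f^0$ for some $C$.

Split the integral over $U\backslash G$ at $\|t\|=q^M$. Use Cauchy–Schwarz on the bounded part and (6) on the rest. This gives
$$|\mathcal D(\xi_N)|\ll q^{-cN}M^{d'}+q^{CN-\epsilon M/2}.$$
Taking $M$ to be a large multiple of $N$, we get $\mathcal D(\xi_N)\to0$. So $\xi-\xi_N$ works for large $N$. ∎

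*Proof of Proposition 3.1(2).* By Lemma 3.2, some regular pure tensor $\phi\otimes\bar\phi_2$ has $\lambda(z_f\varphi)\ne0$. For a compact open subgroup $U_0\subset U$, put
$$\phi_1=\mathrm{vol}(U_0)^{-1}\int_{U_0}\theta(u)^{-1}\omega(u)\phi\,du.$$
This does not change $\lambda(z_f\varphi)$. It preserves regularity, because $U$ does not change the span of a tuple.

For an isotropic line $I$, the integral (5) is a $U$-equivariant map to $\mathscr S((I^\perp/I)^r)$. The space $I^\perp/I$ has dimension $2r-2$. So any $r$-tuple in it with moment matrix $T_0$ has dependent first $r-1$ entries; for $r=1$ there is no such tuple.

By (†), the target has no $(U,\theta)$-coinvariants. Hence (5) holds for $\phi_1$ and $I$ once $U_0$ is large. The stabilizer of $\phi$ in $H$ has finitely many orbits on isotropic lines, so one $U_0$ works for all of them. ∎

## 4. Integral models and the Hodge–Tate line

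In §§4–6, fix a place $u$ of $E$ above $v\in R$, of residue characteristic $p$. Let $K$ be a sufficiently large finite extension of $E_u$, with residue field $k$ and structure embedding $\iota:E\to K$. Let $w$ be the place induced by $\bar\iota$.

By [LL1, Lemma 5.2], there is a CM abelian scheme $A_0/O_K$ such that $X=X_{L,K}$ classifies polarized abelian varieties $A$ with $E$-action and level structure. The signature of $A$ is that of $A_0^n$, with one copy of $\iota$ replaced by $\bar\iota$. The level structure is an $L$-orbit of isometries $\eta:V^\infty\to\mathrm{Hom}_E(\hat VA_0,\hat VA)$.

Fix an integral $L_p$-stable lattice in $V_p$. It determines $A$ up to prime-to-$p$ isogeny. Let $\mathcal X^\flat/O_K$ classify such $A$ with action, polarization of the resulting degree, and prime-to-$p$ level structure. We impose no condition on the Lie algebra.

Let $\mathcal X$ be the normalization of $\mathcal X^\flat$ in $X$, and let $Y$ be its special fibre. The scheme $\mathcal X$ is proper, because a signature $(n,0)$ excludes toric degeneration. Prime-to-$p$ Hecke correspondences on it are finite étale.

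After enlarging $K$, the fibre $Y$ is geometrically reduced [BLR]. Then $R^0\Psi\,\mathbb Q_\ell=\mathbb Q_\ell$, and the tube $]s[$ of each geometric point $s$ is connected [Bos].

The *basic locus* $B\subset Y$ is the closed set where, for each place $w'\mid p$ of $E$, the group $A[w'^\infty]$ is isoclinic with the slope of $A_0[w'^\infty]$. For a geometric point $s$, put $\mathsf W(s)=\mathrm{Hom}_E(A_0,A_s)_{\mathbb Q}$. This is a positive definite hermitian space of dimension at most $n$. If its dimension is $n$, then $s\in B$.

Let $X_\infty$ be the tower of infinite level at $p$. Let $z\in X_\infty(C)$, with $C$ complete and algebraically closed. Through $\eta_p$, the Hodge–Tate filtration of $A_z$ is given by a line $\mathfrak l(z)\subset V_w\otimes_{\bar\iota}C$ at $\bar\iota$, and by the hyperplane $\mathfrak l(z)^\perp$ at $\iota$. At other embeddings it is trivial.

The map $z\mapsto\mathfrak l(z)$ is the Hodge–Tate period map [CS]. It is $H(F_v)$-equivariant and invariant under prime-to-$p$ Hecke operators. Let $I(z)\subset V_w$ be the smallest $E_w$-subspace whose extension to $C$ contains $\mathfrak l(z)$. Homomorphisms $A_0\to A_z$ respect Hodge–Tate filtrations, so their images in $V_v$ lie in $I(z)^\perp$.

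For isotropic $I$, let $N_I\subset H(F_v)$ be the unipotent radical of its stabilizer.

**Lemma 4.1.** *The specialization $\mathrm{sp}(z)$ lies outside $B$ if and only if $I(z)$ is isotropic. In particular, $B=\emptyset$ if $v$ splits. If $\mathrm{sp}(z)\notin B$, then:*

1. *the $L_v$-orbit of $I(z)$ is constant on the tube of $\mathrm{sp}(z)$;*
2. *$\mathrm{sp}(z\nu)=\mathrm{sp}(z)$ for all $\nu\in N_{I(z)}$, at every prime-to-$p$ level.*

*Proof.* The first statement is an instance of Hodge–Newton decomposability; compare [CFS]. We use the vector bundles on the Fargues–Fontaine curve attached to $p$-divisible groups [FF, SW].

The bundle of $A_z$, twisted by the inverse of the bundle of $A_0$, is trivial at places not above $v$. Above $v$, it is the modification $\mathcal E$ of $V_v\otimes\mathcal O$ upward along $\mathfrak l$ at $\bar\iota$ and downward along $\mathfrak l^\perp$ at $\iota$. The point is basic exactly when $\mathcal E$ is trivial.

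Put $I=I(z)$ and $j=\dim I$. The upward modification $\mathcal E_I$ of $I\otimes\mathcal O$ has degree one and nonnegative slopes. By minimality of $I$, it has no trivial quotient. So $\mathcal E_I\cong\mathcal O(1/j)$, and the upward modification of $V_w\otimes\mathcal O$ is $\mathcal E^+=\mathcal O(1/j)\oplus\mathcal O^{n-j}$.

If $v$ splits, $\mathcal E^+$ is the $w$-component of $\mathcal E$, and the other component is its dual. Otherwise $\mathcal E\subset\mathcal E^+$ has degree zero. It is then nontrivial exactly when it contains $\mathcal E_I$. This means $I\otimes_\iota C\subset\mathfrak l^\perp$, or equivalently $I\subset I^\perp$.

In both non-basic cases, $I\subset I^\perp\subset V_v$ induces the Harder–Narasimhan filtration, with slopes $1/j,0,-1/j$. In particular $\mathrm{sp}(z)$ determines $j$.

(1) There are finitely many $L_v$-orbits of isotropic $j$-dimensional subspaces $I$. Each set $L_v\mathbb P(I)^{\rm an}$ is compact. Their preimages partition the connected tube into finitely many closed sets, so only one is nonempty.

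(2) An element $\nu\in N_I$ preserves the Hodge–Tate filtration. By [SW, Theorem B], it is a quasi-automorphism of $A_z[p^\infty]$ over $O_C$. It is the identity on the Harder–Narasimhan graded pieces, so it is the identity over the residue field. Compare [CS, §4.2].

Let $\mathcal T\subset X_C^{\rm an}$ be the tube over the image of $\mathrm{sp}(z)$ in $\mathcal X^\flat$. By Serre–Tate theory, it classifies $p$-divisible groups with level structure, together with a quasi-isogeny modulo $p$ from $A_z[p^\infty]$ that is an isomorphism on the reduced special fibre.

The group $N_I$ acts on the rigid space $\mathcal T$ by changing this quasi-isogeny, and the orbit of $z$ is $zN_I$. The set $\pi_0(\mathcal T)$ is a finite fibre of $\mathcal X\to\mathcal X^\flat$. Since $N_I$ is divisible, it acts trivially on this set. ∎

## 5. Away from the basic locus

Let $x\in (V^{\infty,p})^m$ have a totally positive moment matrix in $\mathrm{Herm}_m(F)$. Let $H_x$ be its stabilizer. Let $\mathcal Z_x\to\mathcal X$ classify quasi-homomorphisms $\tilde x:A_0^m\to A$ that induce $x$ modulo $L^p$, and whose denominator at $p$ divides $p^e$. Here $e$ is large and may be increased freely. This morphism is finite and unramified, and $H_x(\mathbb A_F^{\infty,p})$ acts on the prime-to-$p$ tower over $\mathcal Z_x$.

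The next argument is in the style of Chai's work on Hecke orbits [Cha].

**Lemma 5.1.** *Let $S\subset Y_{\bar k}$ be closed and stable under prime-to-$p$ Hecke correspondences. If $s\in S$ and $d=\dim\mathsf W(s)<n$, then $\dim\overline{\{s\}}\le\dim S-d$.*

*Proof.* We induct on $d$; the case $d=0$ is trivial. Choose a basis $x$ of a hyperplane in $\mathsf W(s)$. Then $s$ lifts to a point of $S_1=\mathcal Z_x\times_{\mathcal X}S$. We claim that this point is not a generic point of $S_1$.

Choose a split place $v'\notin R$, and pass to infinite level at $v'$. The group $H_x(F_{v'})=\mathrm{GL}_a(F_{v'})$, with $a=n-d+1\geq 2$, acts on the generic points of the tower over $S_1$. A compact open subgroup has finitely many orbits on them.

The assignment $s'\mapsto\eta_{v'}^{-1}(\mathsf W(s')\otimes F_{v'})$ is equivariant. Its value at $s$ has orbit $\mathrm{GL}_a/(\mathrm{GL}_1\times\mathrm{GL}_{a-1})$, which is not compact. This proves the claim.

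Take a generic point of $S_1$ specializing to the lift of $s$, and let $s'\ne s$ be its image in $S$. Then $\dim\mathsf W(s')$ is $d-1$ or $d$. The claim, applied to $s'$, excludes $d$. Apply the induction hypothesis to $s'$. ∎

From now on $m=r$. Fix an $L_p$-invariant function $\phi_p=\phi_v\otimes\phi_p^v$ such that $\phi_v$ is $w$-null.

For $L'\subset L_v$, let $Z_{L'}$ classify a point of $X_{L'L^v,K}$ together with an $\tilde x$ as above, with no bound on denominators. It is a disjoint union of smooth projective $(r-1)$-folds. Putting $y=\eta_p^{-1}\tilde x$ makes $\phi_p(y)$ a locally constant function on it.

Let $c(x)=\phi_p(y)[Z_{L_v}]$, viewed as a cycle on the generic fibre of $\mathcal Z_x$. By [LL1, Lemma 5.4], we have on $X$
$$Z_T(\phi_p\otimes\phi^p)=\sum_{x\bmod L^p,\ T(x)=T}\phi^p(x)\,c(x).\tag8$$

**Lemma 5.2.** *The specialization of $c(x)$ to $\mathcal Z_{x,\bar k}$ is supported over $B$.*

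*Proof.* Let $D\subset\mathcal Z_{x,\bar k}$ be irreducible of dimension $r-1$ and not contained in the preimage of $B$. Consider the Berkovich points $z$ of $Z_{L',\mathbb C_p}$ that specialize to the generic point of $D$. Give each the weight $d(z)=[\widetilde{\mathscr H(z)}:\bar k(D)]$.

Apply the reduced fibre theorem to the normalizations of $\mathcal Z_x$ in the components of $Z_{L'}$. Specialization commutes with proper pushforward, so we obtain two facts:

- The multiplicity of $D$ is $\sum_z\phi_p(y(z))d(z)$, computed at level $L_v$.
- For $L''\subset L'$, the weights of the points above a point $z$ of level $L'$ sum to $[L':L'']\,d(z)$.

For isotropic $I$, let $\mu(L',I)$ be the sum of $\phi_p(y(z))d(z)$ over the points of level $L'$ with $I(z)\in L'I$. By Lemma 4.1, it suffices to show that $\mu(L_v,I)=0$ for each $I$.

Choose $L''\subset L'$ normal in $L_v$. Deck transformations show that $\mu(L'',hI)$ is independent of $h\in L_v$. So $\mu(L',I)$ and $\mu(L_v,I)$ are both positive multiples of $\mu(L'',I)$. It therefore suffices to find one $L'$ with $\mu(L',I)=0$.

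Let $y\in(I^\perp)^r$ have moment matrix $T(x)$. Its entries are independent modulo $I$, so $\nu\mapsto\nu y-y$ is a surjective homomorphism $N_I\to I^r$. Since $\phi_v$ is null and compactly supported, there is a compact open subgroup $N_0\subset N_I$ with
$$\int_{N_0}\phi_v(\nu^{-1}y)\,d\nu=0\quad\text{for all such }y.$$
Take $L'=\bigcap_{\nu\in N_0}\nu L_v\nu^{-1}$. Then $N_0$ acts on $Z_{L'}$.

Each point counted by $\mu(L',I)$ lifts to infinite level with $I(z)=I$. By Lemma 4.1(2), $z$ and $z\nu$ have the same specialization as field-valued points of $\mathcal Z_x$. So $N_0$ permutes these points and preserves their weights. The sum of $\phi_p(y(z))$ over each orbit is zero. ∎

Let $i:Y\to\mathcal X$ and $j:X\to\mathcal X$ be the inclusions, and put $\mathcal K=i^*Rj_*\mathbb Q_\ell$. We use the same symbol for its pullbacks.

Let $\mathcal Z^{\rm cl}\subset\mathcal Z_{x,k}$ be the special fibre of the closure of the support of $c(x)$. For any closed $\mathcal Z$ with $\mathcal Z^{\rm cl}\subset\mathcal Z\subset\mathcal Z_{x,k}$, specialization defines $\int_{c(x)}$ on $H^{2r-1}(\mathcal Z,\mathcal K(r))$. Let $\mathcal Z^\circ$ be the part of $\mathcal Z$ not lying over $B$.

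**Proposition 5.3.** *The functional $\int_{c(x)}$ vanishes on the image of $H^{2r-1}_c(\mathcal Z^\circ,\mathcal K(r))$.*

*Proof.* Nearby cycles preserve perversity [BBD, §4.4]. So the closure of the support of $R^b\Psi\,\mathbb Q_\ell$ has dimension at most $n-1-b$. It is Hecke stable. By Lemma 5.1, its preimage in $\mathcal Z^\circ_{\bar k}$ has dimension at most $r-1-b$. Hence
$$H^a_c(\mathcal Z^\circ_{\bar k},R^b\Psi\,\mathbb Q_\ell)=0\quad\text{for }a+b>2r-2-b.$$
Thus $R\Gamma_c(\mathcal Z^\circ_{\bar k},R\Psi\,\mathbb Q_\ell)$ lies in degrees at most $2r-2$. Its cohomology $Q$ in degree $2r-2$ is a quotient of $H_c^{2r-2}(\mathcal Z^\circ_{\bar k},\mathbb Q_\ell)$.

On this last group, the geometric trace along $c(x)$ is the pairing with the specialization of $c(x)$. It is zero by Lemma 5.2. By the Hochschild–Serre spectral sequence, our functional factors through the map $H^1(K,Q(r))\to H^1(K,\mathbb Q_\ell(1))$ induced by that trace. ∎

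## 6. Vanishing of the bad local heights

Fix $\phi_1,\phi_2$ as in Proposition 3.1 at the places of $R$, and standard elsewhere. Fix a level $L$ under which both are invariant.

**Theorem 6.1.** *There is $t_u\in\mathbb S$ with $\chi(t_u)\neq0$ such that, whenever $s_1$ is $t_u$ times a trivializing element, the local index at $u$ of the cycles (3) vanishes for all $T_i$ and $g_i$.*

### Split places

Take $t_u=1$. By symmetry, we may assume that $\phi_{1v}$ is $w$-null. Write $c_1$ as in (8).

For each $x$ that occurs, the image of $\mathcal Z_{x,k}$ misses the closure of $c_2$. Otherwise, regularity at a place of $R'$ prime to $p$ would give a point $s$ with $\dim\mathsf W(s)=n$, whereas $B=\emptyset$.

So $\gamma_2$ defines a class in $H^{2r-1}(\mathcal Z_{x,k},\mathcal K(r))$. Proposition 5.3, with $\mathcal Z^\circ=\mathcal Z=\mathcal Z_{x,k}$, gives $\int_{c(x)}\gamma_2=0$. This proves the theorem when $v$ splits.

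### Separating the cycles

Now let $v$ be non-split. Put
$$\Omega_i=\bigcup_{y\in\operatorname{supp}\phi_{iv}}\mathbb P(y^\perp)^{\rm an}\subset\mathbb P(V_v)^{\rm an}.$$
These sets are compact and $L_v$-stable. They are disjoint by regularity. Choose an $L_v$-stable finite union of affinoids that contains $\Omega_2$ and misses $\Omega_1$. Let $\mathcal U\subset X^{\rm an}$ be the complement of its Hodge–Tate preimage.

The open set $\mathcal U$ is stable under prime-to-$p$ Hecke correspondences. It contains every $c_1$ and misses every $c_2$. By (L4), (8) and the projection formula, it suffices to find $t\in\mathbb S$ with $\chi(t)\ne0$ and
$$\int_{c(x)}t\alpha=0\quad\text{for all }x\text{ and all }\alpha\in H^{2r-1}(\mathcal U,\mathbb Z_\ell(r)).\tag9$$
Here $c(x)$ is formed with $\phi_{1p}$. We then take $t_u$ to be the transpose of $t$, so that $\chi(t_u)=\overline{\chi(t)}$.

Let $\mathcal F=R\mathrm{sp}_*\mathbb Z_\ell$, for $\mathrm{sp}:\mathcal U\to Y$. On a suitable admissible blow-up, $\mathcal U$ is the tube of a closed subset. So Berkovich's comparison theorem [Ber, Theorem 3.1] and proper base change show that $\mathcal F$ is constructible, and that
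$$R\Gamma(S,\mathcal F)=R\Gamma(\,]S[\,\cap\,\mathcal U,\mathbb Z_\ell)\tag{10}$$
for every locally closed $S$ in an étale $Y$-scheme.

Let $s$ be a non-basic closed point in the image of $\mathcal Z^{\rm cl}$. It lifts to a point $z$ with $I(z)\subset y^\perp$ for some $y\in\operatorname{supp}\phi_{1v}$. By Lemma 4.1(1), the whole tube of $s$ maps into $\Omega_1$, so it lies in $\mathcal U$. Hence
$$\mathcal K\to\mathcal F\otimes\mathbb Q_\ell\ \text{ is an isomorphism on the non-basic part of }\mathcal Z^{\rm cl}.\tag{11}$$

### Uniformization

At a basic closed point, the ratio of the Frobenius endomorphisms of $A$ and $A_0$ has absolute value one at every place. It is therefore a root of unity, and it is trivial since $L^p$ is neat. By the theorems of Chebotarev, Tate and Zarhin, $\mathsf W(s)$ then has dimension $n$ at every basic geometric point.

The space $V'=\mathsf W(s)$ is totally positive definite and agrees with $V$ away from $p$. So there are finitely many possibilities for it. Put $H'=\mathrm U(V')$ and $J=H'(F\otimes\mathbb Q_p)$. The completion of $\mathcal X^\flat$ along its basic locus is
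$$\coprod_{V'}H'(F)\backslash\,\mathcal N\times H'(\mathbb A_F^{\infty,p})/L^p,$$
where $\mathcal N$ is the Rapoport–Zink space framed by $A_0\otimes V'$ over $k$ [RZ, Theorems 6.23 and 6.30].

The restrictions on $p$ and on lattices in [RZ] concern local conditions that we have not imposed. The uniformization itself uses only the description of isogeny classes just given, Serre–Tate theory, and the representability of spaces of quasi-isogenies [RZ, 2.9, 2.16].

To simplify notation, we treat one $V'$. All Hecke operators below can be chosen for the finitely many $V'$ at once.

Let $\mathcal M$ be the preimage of $\mathcal U$ in the level $L_p$ cover of the generic fibre of $\mathcal N$. It is $J$-stable, because $J$ changes only the framing. Put
$$\mathbf A=C^\infty\big(H'(F)\backslash H'(\mathbb A_F^\infty)/L^p,\ \mathbb Z_{(\ell)}\big).$$
For a smooth torsion $J$-module $P$, let $\mathbf H(P)$ be the cohomology in degree $2r-1$ of the stack $[\mathcal M/J]$ with coefficients in $P(r)$; see [Sch].

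The space $]B[\,\cap\,\mathcal U$ is fibred over this stack, and the fibre is the profinite set on which the functions in $\mathbf A$ are defined. By (10),
$$H^{2r-1}(B,\mathcal F/\ell^m(r))=\mathbf H(\mathbf A/\ell^m).\tag{12}$$

Let $\mathcal Z^b$ be the preimage of $B$ in $\mathcal Z_x$. If it is nonempty, then $x=h^{-1}x'$ with $x'\in V'^r$ and $h\in H'(\mathbb A_F^{\infty,p})$. By Witt's theorem, $\mathcal Z^b$ is uniformized in the same way by the stabilizer $H'_{x'}$ and the closed locus $\mathcal N(x')\subset\mathcal N^{\rm red}$ where $p^ex'$ is a homomorphism. Thus
$$H^{2r-1}(\mathcal Z^b,\mathcal F/\ell^m(r))=\mathbf H_x(\mathbf A_x/\ell^m).\tag{13}$$
Here $\mathbf A_x$ is the analogous space of functions for $H'_{x'}$. The functor $\mathbf H_x$ is defined using $J_{x'}$ and the tube of $\mathcal N(x')$ in $\mathcal M$. Pullback from (12) to (13) is induced by the restriction map $f\mapsto f(\,\cdot\,h)$.

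**Lemma 6.2.** *There is an open pro-$p$ subgroup $J_1\subset J$ with the following property. For any $m$, any smooth $\mathbb Z/\ell^m[J]$-module $P$, and any endomorphism $a$ of $P$ that kills $P^{J_1}$, the power $a^{2r}$ kills $\mathbf H(P)$. The same holds for $\mathbf H_x$, with a subgroup $J_{x,1}\subset J_{x'}$.*

*Proof.* The group $J$ acts properly on $\mathcal N^{\rm red}$ [RZ, 2.34]. It acts cocompactly, since the basic locus has finite type. Choose a quasi-compact open set whose translates cover, and an open pro-$p$ subgroup stabilizing it.

This gives an étale cover of $[\mathcal M/J]$. Each term of its Čech nerve is a finite disjoint union of stacks $[\mathcal M_\alpha/J_\alpha]$. Here $J_\alpha$ is open and pro-$p$, and $\mathcal M_\alpha$ is the tube of a quasi-compact open set.

By (10), $H^*(\mathcal M_\alpha,\mathbb F_\ell(r))$ is finite. Exhaust $\mathcal M_\alpha$ by $J_\alpha$-stable quasi-compact opens. Their cohomology groups are finite smooth modules with finite inverse limit, so they form an essentially constant pro-system. Choose an open normal subgroup $J'_\alpha\subset J_\alpha$ acting trivially on the limit.

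Invariants under pro-$p$ groups are exact. It follows that a module with no $J'_\alpha$-invariants has no cohomology on $[\mathcal M_\alpha/J_\alpha]$: first over $\mathbb F_\ell$, and then over $\mathbb Z/\ell^m$ by dévissage. So the cohomology of $P$ on this stack equals that of its summand $P^{J'_\alpha}$.

Let $J_1$ be the intersection of the $J'_\alpha$ in Čech degrees less than $2r$. Then $a$ kills each of the $2r$ graded pieces of $\mathbf H(P)$. The proof for $\mathbf H_x$ is identical, since $\mathcal Z^b$ has finite type. ∎

### Periods

Let $\mathbf A^0\subset\mathbf A$ consist of the functions $f$ such that
$$\int_{H'_{x'}(F)\backslash H'_{x'}(\mathbb A_F^\infty)}f(gh)\,dg=0$$
for all linearly independent $x'\in V'^r$ and all $h\in H'(\mathbb A_F^\infty)$. This submodule is saturated, and it is stable under $J$ and $\mathbb S$.

**Lemma 6.3.** *Every $\chi$-eigenvector $f\in\mathbf A\otimes\mathbb C$ lies in $\mathbf A^0\otimes\mathbb C$.*

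*Proof.* Lift $f$ to $G$ by the theta correspondence, using the Gaussian at infinity and any finite Schwartz function $\phi'$. The Fourier coefficient at $T(x')$ is the integral of the above periods against $\phi'(h^{-1}x')$. Since $\phi'$ is arbitrary, it suffices to show that the lift is zero.

Its constant terms are theta lifts to $\mathrm U(j,j)$ with $j<r$. A nonzero such lift would force non-tempered Satake parameters for $f$ at almost all split places. So the lift is cuspidal.

Let $\pi'$ be an irreducible constituent of the representation it generates. Then $\pi'_\infty=\pi_\infty$, and $\pi'$ is tempered everywhere [LL1, Remark 1.4]. At almost all split places, $\pi'$ agrees with $\pi$, up to a global duality. By [Ram, Theorem A], the same holds for their base changes.

So $\pi'$ and $\pi$ have the same partial $L$-function. Tempered local factors are finite and nonzero at $\frac12$, and $L(\frac12,\pi)=0$. Hence $L(\frac12,\pi')=0$. By the Rallis inner product formula, the lift of $\pi'$ to $H'$ vanishes. By adjunction, the lift of $f$ is orthogonal to every such $\pi'$, so it is zero. ∎

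### Proof of (9)

The algebra $\mathbb S$ acts semisimply on the finite-dimensional space $\mathbf A^{J_1}\otimes\mathbb C$. By Lemma 6.3, some $t_1\in\mathbb S$ with $\chi(t_1)\ne0$ kills $(\mathbf A/\mathbf A^0)^{J_1}$. Put $t=t_1^{2r}$. It does not depend on $x$.

Fix $x$, and let $\mathbf A_x^0\subset\mathbf A_x$ be the functions of integral zero. Restriction maps $\mathbf A^0$ into $\mathbf A_x^0$.

By weak approximation, a function in $\mathbf A_x$ that is invariant under $H_x(\mathbb A_F^{\infty,p})$ is constant. So the degree character of the Hecke algebra of this group does not occur in the unitary module $(\mathbf A_x^0)^{J_{x,1}}\otimes\mathbb C$. Choose an integral Hecke operator $t_0$ for this group that kills this module and has $\deg t_0\ne0$.

Put $\mathcal Z=\mathcal Z^{\rm cl}\cup\mathcal Z^b$. It is stable under these Hecke operators. Consider
$$\beta=t_0^{2r}\big((t\alpha)|_{\mathcal Z}\big)\in H^{2r-1}(\mathcal Z,\mathcal F(r)).$$
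Work modulo $\ell^m$. By Lemma 6.2, $(t\alpha)|_B$ maps to zero in $\mathbf H((\mathbf A/\mathbf A^0)/\ell^m)$. So it comes from $\mathbf H(\mathbf A^0/\ell^m)$. Its pullback to $\mathcal Z^b$ therefore comes from $\mathbf H_x(\mathbf A_x^0/\ell^m)$, which $t_0^{2r}$ kills by Lemma 6.2 again.

Thus $\beta|_{\mathcal Z^b}$ vanishes modulo every $\ell^m$. So $\beta$ comes from $H_c^{2r-1}(\mathcal Z^\circ,\mathcal F(r))$. By (11) and Proposition 5.3, $\int_{c(x)}\beta=0$.

Finally, $t_0$ acts by finite étale correspondences on $Z_{L_v}$ that preserve $\phi_{1p}(y)$. Hence
$$0=\int_{c(x)}\beta=(\deg t_0)^{2r}\int_{c(x)}t\alpha.$$
This proves (9), and with it Theorem 6.1. ∎

## 7. Proof of Theorem A

It remains to remove the bad terms on the analytic side.

**Lemma 7.1.** *In the situation of (L3), for $w\in R'$ and $g_2\in G(\mathbb A_F^R)$,*
$$\int_{\mathfrak F}\bar\varphi_1(g_1)\,\mathfrak E_w(g_1,g_2)_{T_2}\,dg_1=0,$$
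*provided the level defining $\mathfrak F$ is small enough.*

*Proof.* Since $\Phi_w$ is regular, its standard section $f^{(s)}$ is supported in the big cell, compactly modulo the Siegel parabolic. Let $\tilde f^{(s)}$ be the section with the same support and with $\tilde f^{(s)}(\mathtt w\,n(b))=f^{(0)}(\mathtt w\,n(b))$.

Then $(f^{(s)}-\tilde f^{(s)})/s$ is a holomorphic section. Let $f'_w$ be its value at $s=0$. The Whittaker integrals of $\tilde f^{(s)}$ at the identity do not depend on $s$. So
$$W'_T(0,1,\Phi_w)=W_T(0,1,f'_w)\quad\text{for all }T.$$

Consider the Eisenstein series $E(0,g,f'_w\otimes f_{\Phi^w})$, with $g$ trivial at $R'$. Its singular Fourier coefficients vanish, by regularity at a second place of $R'$. A nonsingular $T$ contributes only if $\mathrm{Diff}(T,V)\subset\{w\}$, and incoherence then forces equality. So this series equals $\mathfrak E_w(g)$.

By the doubling identity, its integral against $\bar\varphi_1(g_1)$ is a multiple of $L(\frac12,\pi)=0$, for every $g_2$. Take the $T_2$-th Fourier coefficient. ∎

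Now use the test functions of §6. Choose $\varphi_1,\varphi_2$, spherical outside $R$, so that the product of zeta integrals in (1) is nonzero. With $s$ from Lemma 2.1, put
$$s_2=s^2,\qquad s_1=s^2\prod_{u\text{ above }R}\frac{t_u}{\chi(t_u)}.$$
Then $\chi(s_1)=\chi(s_2)=1$.

By Theorem 6.1, $\mathfrak h_{T_1,T_2}$ is the entire height $\langle c_1,c_2\rangle$. By (4), Lemma 7.1 and (L2),
$$\mathrm{vol}^\natural(L)\int_{\mathfrak F}\bar\varphi_1(g_1)\sum_{T_1>0}\langle c_1,c_2\rangle\,dg_1=\int_{\mathfrak F}\bar\varphi_1(g_1)\,E'(0,(g_1,g_2),\Phi)_{T_2}\,dg_1.\tag{14}$$

Only positive definite indices occur in the two generating series, because the $\phi_{iv}$ are supported on linearly independent tuples for $v\in R'$. By the doubling identity, the right side of (14) is a Fourier coefficient of the conjugate of a holomorphic cusp form. So only $T_2>0$ occurs there too.

Sum over $T_2$ and integrate against $\varphi_2(g_2)$. By [Rau], the left side becomes $\langle\Theta_{\phi_1}(\varphi_1),\Theta_{\phi_2}(\varphi_2)\rangle^\natural$. By (L2), the right side becomes the right side of (1). So (1) holds for these test vectors.

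As functions of the components at $R$, both sides of (1) are $G(F_R)^2\times H(F_R)$-invariant forms. By (L1), both are multiples of $\prod_{v\in R}\mathfrak Z_v^\natural$. They agree at a vector where this product is nonzero, so they agree everywhere. Since $R$ was chosen to contain all places where the given test vectors are ramified, (1) holds for those vectors.

If $L'(\frac12,\pi)\ne0$, then (1) shows that the map $(\varphi,\phi)\mapsto\Theta_\phi(\varphi)$ is nonzero. It is $H(\mathbb A_F^\infty)$-equivariant and factors through $\sigma$. This proves (2). ∎
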